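\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\rto}{\rightarrow}
\newcommand{\F}{\mathbb{F}}
\newcommand{\QC}{Q_{\mathrm{CNF}}}
\newcommand{\QH}{Q_{\mathrm{Horn}}}

\begin{document}

\title[Critical sets and the query complexity of proper learning]{On critical sets and the number of queries needed to learn CNF and Horn formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that CNF formulas, and hence DNF formulas, cannot be learned with polynomially many membership queries and proper equivalence queries of polynomial size, even with unlimited computation. Equivalently, they have no polynomial certificates. For targets with $n$ variables and $m$ clauses, and hypotheses with at most $s$ clauses, the optimal number of queries is $2^{\Theta(n\log m/\log s)}$ over a wide range of the parameters. The proof starts from a closure system with exponentially many critical sets and imitates it by a short random formula. The same method shows that learning Horn formulas with $m\geq n$ clauses takes $m^2n$ queries, up to a factor polynomial in $\log s$. Thus, the algorithm of D.~Angluin, M.~Frazier and L.~Pitt is optimal up to logarithmic factors.
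\end{abstract}

\maketitle

\section{Introduction}

A basis of a closure system, or more generally a CNF representation of a Boolean function, is often not given in advance and has to be recovered by questioning an expert. In the model of D.~Angluin \cite{A88}, a learner may ask whether a set satisfies the unknown formula, or propose a formula and receive a counterexample. Learning is \emph{proper} if the proposed formulas are of the same type as the unknown one.

For Horn formulas with $n$ variables and $m$ clauses, D.~Angluin, M.~Frazier and L.~Pitt \cite{AFP} found a proper learner that makes $O(m^2n)$ queries. M.~Arias and J.L.~Balc\'azar \cite{AB} showed that its output is the canonical basis of J.L.~Guigues and V.~Duquenne \cite{DG}. The best lower bounds known to us are of order $mn$; see M.~Arias et al.\ \cite{AFKS} for a discussion of this gap.

For general CNF formulas, or dually DNF formulas, the question has been whether polynomially many queries of polynomial size suffice at all. L.~Hellerstein, K.~Pillaipakkamnatt, V.~Raghavan and D.~Wilkins \cite{HPRW} proved that this is equivalent to the existence of \emph{polynomial certificates}, see also T.~Heged\H{u}s \cite{He}. This means that a function with no short formula must already show this defect on a small set of arguments. Whether DNF formulas have such certificates was left open.

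The closest earlier result is due to L.~Hellerstein and V.~Raghavan \cite{HR}. They proved a superpolynomial lower bound when hypotheses are limited to $m^{1+\varepsilon}$ clauses, for some $\varepsilon<1$, and gave a proper learner with $2^{\widetilde O(\sqrt n)}$ queries for targets of polynomial size. Without membership queries, a superpolynomial bound goes back to Angluin \cite{A90}. V.~Feldman \cite{Fe} ruled out proper learning in polynomial \emph{time} unless $\mathrm{NP}=\mathrm{RP}$, but this does not bound the number of queries.

We answer the question in the negative, with no complexity assumption (Corollary \ref{cert}), and determine the logarithm of the number of queries up to a constant factor (Theorem \ref{mainCNF}). Then we close the gap for Horn formulas with $m\geq n$, up to logarithmic factors (Theorem \ref{mainH}).

Our point of view resembles that of K.~Adaricheva and J.B.~Nation \cite{AN}. They study the size of a basis one critical set at a time: each critical set forces an implication, while the premise of that implication may be a much smaller subset, which is hard to find. We set two similar facts against each other. The learner is shown a function with very many critical sets, so that no short hypothesis can describe it. The true target has few implications, whose random premises are chosen so that each of those critical sets contains one of them. The main work is to keep membership queries from exposing the difference.

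Section \ref{prem} contains the definitions and the cited results. In section \ref{guard} we construct a short formula that screens the critical sets from membership queries (Lemma \ref{long}). It is applied to CNF formulas in section \ref{cnf}. Section \ref{gap} provides a weaker screen made of implications only (Lemma \ref{block}), and section \ref{horn} applies it to Horn formulas.

\section{Preliminaries}\label{prem}

Logarithms are to base $2$, and $[k]=\{1,\dots,k\}$. An assignment to a finite set $S$ of variables is identified with the set $X\subseteq S$ of true variables. A \emph{clause} is written $A\rto\bigvee B$, where $A,B\subseteq S$ are disjoint. A set $X$ \emph{violates} it if $A\subseteq X$ and $B\cap X=\emptyset$. A \emph{CNF} is a set of clauses. It \emph{accepts} the sets that violate none of them and \emph{rejects} the others. A CNF is \emph{Horn} if $|B|\leq 1$ in each clause. For $B=\{b\}$ we get an \emph{implication} $A\rto b$, and for $B=\emptyset$ we write $A\rto\bot$.

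The sets accepted by a set $\Sigma$ of implications are the \emph{closed sets} of a closure system, and $\Sigma$ is a \emph{basis} of that system. A non-closed set $C$ is \emph{quasi-closed} if $C\cap X$ is closed for each closed $X\not\supseteq C$. It is \emph{critical} if no proper subset with the same closure is quasi-closed. By \cite{DG}, a basis needs a separate implication for every critical set. Our proofs rest on the following elementary form of this principle, and on a quantitative version of it in Lemma \ref{long}.

\begin{lem}\label{meet}
If a CNF with at most $s$ clauses rejects each member of a family of more than $s$ sets, then it rejects the intersection of two distinct members.
\end{lem}
\begin{proof}
Two members violate the same clause, and then so does their intersection.
\end{proof}

A \emph{teacher} holds a formula, the \emph{target}. In a \emph{membership query}, the learner names a set and is told whether the target accepts it. In an \emph{equivalence query}, the learner names a CNF, the \emph{hypothesis}. If it is equivalent to the target, the learner \emph{succeeds}. Otherwise the teacher returns a set, of its own choice, on which the two differ. Learners may be randomized, and their running time is not restricted.

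\begin{df}
Let $\QC(n,m,s)$ be the least $Q$ for which some learner, using hypotheses with at most $s$ clauses, succeeds within $Q$ queries with probability at least $2/3$, for every target CNF with $n$ variables and at most $m$ clauses, and every teacher. Define $\QH(n,m,s)$ in the same way for Horn targets.
\end{df}

Hypotheses need not be Horn in the definition of $\QH$. This only strengthens our lower bound. We will use three known results.

\begin{thm}\label{AFP}\cite{AFP}
Horn formulas with $n$ variables and $m$ clauses can be learned with $O(m^2n)$ membership queries and $O(mn)$ equivalence queries, whose hypotheses are Horn formulas with $O(mn)$ clauses.
\end{thm}

\begin{thm}\label{Harris}\cite{Ha}
For finitely many independent $0/1$ random variables, conditioning on an increasing event does not raise the probability of a decreasing event.
\end{thm}

The third is obtained by taking powers of expanders of constant degree, see S.~Hoory, N.~Linial and A.~Wigderson \cite{HLW}.

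\begin{prop}\label{exp}
For every $0<\lambda\leq 1/2$, every finite non-empty set carries a regular multigraph, with loops allowed, of degree $\lambda^{-O(1)}$ and with the following property. If a subset contains a fraction $y$ of the vertices, then it contains both ends of at most a fraction $y^2+\lambda y(1-y)$ of the directed edges.
\end{prop}

\section{Screening the critical sets}\label{guard}

We begin with an example that shows both the plan and the obstacle.

\begin{exm}\label{trans}
Let $S$ consist of an element $w$ and disjoint groups $G_1,\dots,G_r$ of size $g\geq2$. Take the implications $C\rto w$, where $C$ omits $w$ and exactly one element of each group. All proper subsets of such a $C$ are closed, so these $g^r$ sets are critical. By Lemma \ref{meet}, every CNF for this system has at least $g^r$ clauses.

Now split $S\setminus\{w\}$ at random into parts $P_0,\dots,P_r$, and take the $r+1$ implications $P_i\rto w$. Every critical set $C$ contains some $P_i$, so it is still rejected. A fixed set that omits a constant fraction of $S$ is very likely to be accepted by both systems, when $g$ is large compared with $\log r$.

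The two systems do differ on sets that omit an intermediate number of elements. A learner can find some $P_i$ by deleting the elements of $C$ one by one.
\end{exm}

Thus we need a short CNF that rejects all the intermediate sets, but is of no help in rejecting the critical ones. D.~Angluin and M.~Kharitonov \cite{AK} used digital signatures to make membership queries useless to an efficient learner. Our learner is not efficient, and we use pointers instead, a device familiar from M.~G\"o\"os, T.~Pitassi and T.~Watson \cite{GPW}. The element $w$ will be replaced by $\bot$.

Fix an integer $b\geq 3$, put $N=2^b$, and let $r\leq N$ be a power of two. The variables are arranged in $N$ \emph{blocks}, and the blocks in $r$ \emph{groups} of $N/r$ blocks each. Every block has
\begin{itemize}
\item $b$ \emph{data} variables;
\item $b-1$ variables encoding a \emph{counter}, which is a residue modulo $N/2$;
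\item $b$ variables encoding a \emph{pointer}, which is the name of a block.
\end{itemize}
Variables of the last two kinds are \emph{control} variables. A \emph{hole} of a set $X$ is a data variable outside $X$. A block is \emph{heavy} in $X$ if it has at least $b/2$ holes.

\begin{df}
The \emph{screen} $\Gamma$ accepts $X$ iff
\begin{itemize}
\item[(1)] every block that is not heavy has at most one hole;
\item[(2)] in every group, at most one block has exactly one hole;
\item[(3)] every heavy block with counter $t$ points to a heavy block with counter $t+1$.
\end{itemize}
The Boolean function $F$ accepts $X$ iff $\Gamma$ accepts $X$ and some block is heavy in $X$.
\end{df}

\begin{lem}\label{screen}
The screen $\Gamma$ has a CNF with at most $N^8$ clauses. If $\Gamma$ accepts $X$, then either $F$ rejects $X$ and $X$ has at most $r$ holes, or $F$ accepts $X$ and $X$ has at least $bN/4$ holes.
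\end{lem}
\begin{proof}
The screen is a conjunction of conditions indexed by pairs of blocks. Each depends on fewer than $6b$ variables, so it needs at most $2^{6b}=N^6$ clauses.

If no block is heavy, then (1) and (2) leave at most one hole in each group. If some block is heavy, follow the pointers from it. By (3), we meet heavy blocks with all $N/2$ values of the counter, and each has at least $b/2$ holes.
\end{proof}

\begin{lem}\label{long}
If $r\geq 8\log s$, then $F$ has no CNF with at most $s$ clauses.
\end{lem}
\begin{proof}
Call a set \emph{transversal} if it has exactly one hole in each group, its control variables being arbitrary. These sets correspond to the critical sets of Example \ref{trans}, and $F$ rejects them all. If $F$ has a CNF with at most $s$ clauses, then one of its clauses $A\rto\bigvee B$ is violated by a uniformly random transversal set with probability at least $1/s$. We will find a set that violates this clause and is accepted by $F$.

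In a random transversal set, the control variables and the holes of the $r$ groups are all independent. Since the clause can be violated, $B$ has at most one data variable in each group. Each such variable, and each control variable in $A\cup B$, contributes a factor of at most $1/2$ to the probability of violation. Hence there are at most $\log s\leq N/8$ of these variables altogether.

Next, let $a_i$ be the number of data variables of $A$ in the $i$th group. The hole of that group has to avoid them, whence
\[
\frac1s\leq\prod_{i=1}^r\Big(1-\frac{a_ir}{bN}\Big)\leq\exp\Big(-\frac r{bN}\sum_i a_i\Big).
\]
Therefore $\sum_i a_i\leq bN/8$, and at most $N/4$ blocks have more than $b/2$ data variables in $A$.

It follows that we can choose distinct blocks $u_t$, indexed by the residues $t$ modulo $N/2$, such that each has no control variable in $A\cup B$, no data variable in $B$, and at most $b/2$ data variables in $A$. Start with a transversal set that violates the clause. In each $u_t$, turn all data variables outside $A$ into holes, set the counter to $t$, and set the pointer to $u_{t+1}$. Call the result $X$.

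No variable of $A\cup B$ was changed, so $X$ violates the clause. The heavy blocks of $X$ are exactly the $u_t$, and they satisfy (3). The other blocks are as in the transversal set, so (1) and (2) hold. Thus $F$ accepts $X$, a contradiction.
\end{proof}

\section{CNF formulas have no polynomial certificates}\label{cnf}

In this section $n$ is sufficiently large, and
\begin{equation}\label{range}
n^9\leq m,\qquad 4m\leq s\leq 2^{n/(120\log n)}.
\end{equation}
We first imitate $F$ by a short random formula.

\begin{lem}\label{imitate}
There are a function $F$ of $n$ variables that has no CNF with at most $s$ clauses, and a random CNF $\Phi$ with at most $m$ clauses, such that for every set $X$
\[
\Pr[\Phi(X)\neq F(X)]\leq\eta:=2^{-n\log m/(10^4\log s)}.
\]
\end{lem}
\begin{proof}
Take the largest $b$ with $3b2^b\leq n$, and put $N=2^b$. Then $bN\geq n/7$ and $N\geq n/(7\log n)$. Let $r$ be the power of two with $8\log s\leq r<16\log s$. By \eqref{range}, $r\leq N$. Take $\Gamma$ and $F$ from section \ref{guard}, and let them ignore the remaining variables. Lemma \ref{long} still holds, since fixing variables does not lengthen a CNF.

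Put $\ell=\lfloor(\log m)/4\rfloor$ and $a=\lceil r/\ell\rceil$. Color the data variables independently and uniformly with the colors from $[a]\times[2\ell]$. For $i\in[a]$ and an $\ell$-element set $I\subseteq[2\ell]$, let $P_{i,I}$ be the set of variables with color in $\{i\}\times I$. Let $\Phi$ consist of the clauses of $\Gamma$ and all the clauses $P_{i,I}\rto\bot$. Their number is at most $N^8+a4^\ell\leq n^8+n\sqrt m\leq m$.

If $\Gamma$ rejects $X$, then so do $F$ and $\Phi$. Otherwise we have the two cases of Lemma \ref{screen}.

Suppose that $F$ rejects $X$, so that $X$ has at most $r\leq a\ell$ holes. For some $i$, at most $\ell$ holes have a color in $\{i\}\times[2\ell]$. Then at least $\ell$ of these colors are used by no hole, so some $P_{i,I}$ is contained in $X$. Thus $\Phi$ rejects $X$, for every coloring.

Suppose that $F$ accepts $X$, so that $X$ has at least $n/28$ holes. Each hole falls into a given $P_{i,I}$ with probability $1/(2a)$, independently of the others. Hence $\Phi$ rejects $X$ with probability at most $m\exp(-n/(56a))$. Since $a\leq 2r/\ell\leq160\log s/\log m$, this is at most
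\[
m\exp\Big(-\frac{n\log m}{8960\log s}\Big).
\]
As $n/\log s\geq120\log n$, the last expression is at most $\eta$ for large $n$.
\end{proof}

The matching upper bound is a version of the halving argument, as used in \cite{HPRW,He} and, with a majority of sampled formulas, in N.~Bshouty et al.\ \cite{BC}.

\begin{lem}\label{upper}
Let $k=\lfloor\log s/\log(4m)\rfloor$. Then $\QC(n,m,s)=O(mn\,2^{n/k})$.
\end{lem}
\begin{proof}
Let $\mathcal V$ be the set of functions that have a CNF with at most $m$ clauses and agree with all answers received so far. Initially $|\mathcal V|\leq4^{mn}$. Put $\delta=2^{-n/k}/4$. It is enough to find a query that either succeeds or removes at least a fraction $\delta$ of $\mathcal V$.

If, on some $X$, each of the two values is taken by at least a fraction $\delta$ of $\mathcal V$, ask the membership query $X$. Otherwise, let $H$ be the pointwise majority of $\mathcal V$, and draw $2k-1$ members of $\mathcal V$ independently. The probability that at least $k$ of them differ from $H$ on a given set is at most $2^{2k-1}\delta^k<2^{-n}$. Hence $H$ is the majority of some $2k-1$ members. This majority is the conjunction, over all choices of $k$ of the members, of their disjunction. So it has a CNF with at most $4^km^k\leq s$ clauses, which we submit as a hypothesis. A counterexample leaves less than a fraction $\delta$ of $\mathcal V$.
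\end{proof}

\begin{thm}\label{mainCNF}
For $n,m,s$ satisfying \eqref{range}, $\QC(n,m,s)=2^{\Theta(n\log m/\log s)}$.
\end{thm}
\begin{proof}
The upper bound is Lemma \ref{upper}. The factor $mn$ is absorbed because $n/\log s\geq1$.

For the lower bound, take $F$ and $\Phi$ from Lemma \ref{imitate}. For each hypothesis $H$ with at most $s$ clauses, fix a set $X_H$ with $H(X_H)\neq F(X_H)$. Let the target be $\Phi$, and let the teacher answer $H$ by $X_H$ whenever this is a counterexample.

Fix the coin tosses of the learner. Consider the run of $Q$ queries in which membership queries are answered according to $F$, and each hypothesis $H$ is answered by $X_H$. This run does not depend on $\Phi$, and it involves at most $Q$ sets. With probability at least $1-Q\eta$, the formula $\Phi$ agrees with $F$ on all of them. In that case it is the actual run, and the learner does not succeed. Averaging over the coins, we see that success probability $2/3$ requires $Q\geq 2/(3\eta)$.
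\end{proof}

Following \cite{HPRW}, we say that CNF formulas have \emph{polynomial certificates} if there are polynomials $p,q$ with this property: whenever a function of $n$ variables has no CNF with at most $p(m,n)$ clauses, there is a family of at most $q(m,n)$ sets on which no CNF with at most $m$ clauses agrees with it.

\begin{cor}\label{cert}
Neither CNF nor DNF formulas have polynomial certificates, and neither class can be properly learned with polynomially many membership and equivalence queries of polynomial size. For targets with $n^9$ clauses, the least possible value of the larger of the number of queries and the hypothesis size is $2^{\Theta(\sqrt{n\log n})}$.
\end{cor}
Indeed, take $m=n^9$ and $\log s=\lceil\sqrt{n\log n}\,\rceil$ in Lemma \ref{imitate} and Theorem \ref{mainCNF}. The function $F$ needs more than $s$ clauses, yet on any family of fewer than $1/\eta=2^{\Omega(\sqrt{n\log n})}$ sets it agrees with some value of $\Phi$. The statements on DNF follow by negating all functions.

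For hypotheses of polynomial size, Theorem \ref{mainCNF} gives $2^{\Omega(n)}$ queries.

\section{A screen made of implications}\label{gap}

A Horn screen that accepts two sets also accepts their intersection, so it cannot work as well as $\Gamma$. What we can arrange is that any step down from a critical set is about as long as the step to such an intersection. For this we need a code whose erasures can be corrected by implications.

\begin{df}
A \emph{rule system} over the field $\F_q$ consists of a finite set $V$ of \emph{positions}, a non-empty subset $V^*\subseteq V$, and a list of \emph{rules} $x_z=f(x_u,x_v)$, where $u,v,z\in V$, $z\notin\{u,v\}$ and $f:\F_q^2\rto\F_q$. A \emph{word} is a vector $x\in\F_q^V$ satisfying all rules. A set $Y\subseteq V$ is \emph{closed} if it respects the implication $\{u,v\}\rto z$ for each rule. The system is \emph{$\varepsilon$-tight} if $|Y\cap V^*|\leq\varepsilon|V^*|$ for every closed $Y\neq V$.
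\end{df}

The next construction uses the distance amplification of N.~Alon et al.\ \cite{ABNNR}, iterated in the manner of I.~Dinur \cite{Di}.

\begin{lem}\label{code}
For every integer $D\geq2$ there is a $(1/D)$-tight rule system with at least $2^D$ words, in which $q$, $|V|$ and the number of rules are $D^{O(1)}$.
\end{lem}
\begin{proof}
Fix a prime $q$ between $10D^2$ and $20D^2$. Start with $V=V^*=[D]$ and no rules. This system is $(1-1/D)$-tight and has $q^D$ words.

Suppose we have an $\varepsilon$-tight system, where $1/D<\varepsilon<1$. Put $\lambda=\varepsilon^2/10$, take the graph of Proposition \ref{exp} on $V^*$, and choose $E\subseteq\F_q$ with $|E|=\lceil1/\lambda\rceil$. For each directed edge $e=(u,v)$ and each $t\in E$, add a position $(e,t)$ and the rule $x_{(e,t)}=x_u+tx_v$. For distinct $t,t'\in E$, also add the two linear rules that recover $x_u$ and $x_v$ from $x_{(e,t)}$ and $x_{(e,t')}$. Let the added positions form the new $V^*$. Every old word extends to a word of the new system.

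Let $Y$ be a proper closed set of the new system. Its old positions form a proper closed set of the old system, since the old positions together imply all the new ones. The bound in Proposition \ref{exp} increases with $y$. So the fraction of edges with an end outside $Y$ is at least
\[
1-\varepsilon^2-\lambda\varepsilon(1-\varepsilon)\geq(1-\varepsilon^2)(1-\lambda).
\]
For such an edge $e$, at most one position $(e,t)$ lies in $Y$. Hence $Y$ misses at least a fraction $(1-\varepsilon^2)(1-\lambda)^2$ of the new positions, and the new system is $\varepsilon'$-tight for
\[
\varepsilon'=1-(1-\varepsilon^2)(1-\varepsilon^2/5).
\]

Repeat this step until $\varepsilon\leq1/D$. While $\varepsilon\geq1/2$, we have $1-\varepsilon'\geq\frac65(1-\varepsilon)$. So there are $O(\log D)$ such steps, and each multiplies $|V^*|$ by $O(1)$. When $\varepsilon<1/2$, we have $\varepsilon'\leq\frac65\varepsilon^2\leq\varepsilon^{3/2}$, and $|V^*|$ is multiplied by $\varepsilon^{-O(1)}$. The sum of $\log(1/\varepsilon)$ over these later steps is at most $3\log D$. Thus there are $D^{O(1)}$ positions in all, and $O(q)$ rules were added per position.
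\end{proof}

For the system of Lemma \ref{code}, put $U=V\times\F_q$, $U^*=V^*\times\F_q$ and $k=|V^*|$. With a word $x$ associate the set $C_x=U\setminus\{(v,x_v):v\in V\}$, which omits exactly $k$ elements of $U^*$. Call a subset of $U$ \emph{deep} if it omits at least $(2-1/D)k$ elements of $U^*$.

\begin{lem}\label{block}
There is a set $\Sigma_0$ of $D^{O(1)}$ implications on $U$ such that all sets $C_x$ are closed, and every other proper closed set is deep. In particular, $C_x\cap C_y$ is deep for distinct words $x,y$.
\end{lem}
\begin{proof}
Let $\Sigma_0$ consist of the implications
\begin{itemize}
\item[(1)] $\{u\}\times\F_q\rto(z,c)$, for all positions $u\neq z$ and all $c\in\F_q$;
\item[(2)] $(\{u\}\times(\F_q\setminus\{a\}))\cup(\{v\}\times(\F_q\setminus\{b\}))\rto(z,c)$, for all rules $x_z=f(x_u,x_v)$ and all $a,b,c\in\F_q$ with $c\neq f(a,b)$.
\end{itemize}
The set $C_x$ contains no premise of type (1). If it contains a premise of type (2), then $x_u=a$ and $x_v=b$, whence $x_z\neq c$ and $(z,c)\in C_x$. So $C_x$ is closed.

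Let $X\neq U$ be closed. By (1), it omits at least one element over each position. Let $Y$ be the set of positions over which it omits exactly one. By (2), $Y$ is closed in the rule system. If $Y=V$, then (2) also shows that the omitted elements form a word. Otherwise $|Y\cap V^*|\leq k/D$, and $X$ is deep.
\end{proof}

\section{The algorithm of Angluin, Frazier and Pitt is nearly optimal}\label{horn}

A Horn target cannot be hidden completely. We will arrange that the learner has to discover about $mn$ separate pieces of it, and that each discovery costs about $m$ queries.

\begin{thm}\label{mainH}
There is an absolute constant $c$ such that, whenever $s\geq m\geq4$ and $\min(m,n)\geq(\log s)^c$,
\[
\QH(n,m,s)\geq\frac{m^2\min(m,n)}{(\log s)^c}.
\]
This holds already for targets that consist of implications.
\end{thm}

We first describe the target. Apply Lemma \ref{block} with $D=\lceil\log s\rceil+2$, so that there are at least $4s$ words. Choose an integer $B=(\log s)^{O(1)}$ that is at least $\max(16,D,|U|,|\Sigma_0|)$, and put
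\[
M=\Big\lfloor\frac m2\Big\rfloor,\quad T=\Big\lfloor\frac{\min(m,n)}{2B}\Big\rfloor,\quad L=B^2,\quad p=\frac LM,\quad R=\frac{MT}{120L^2}.
\]
For $c$ large enough, $T\geq2$ and $M\geq300L^2$. In particular, $p\leq1/2$ and $R\geq1$.

Let $S$ consist of an element $w$ and $T$ disjoint copies $U_1,\dots,U_T$ of $U$. Then $|S|\leq n$. Any other variables are ignored by the target and are false in our counterexamples. For $i\in[M]$ and $j\in[T]$, form $P_{ij}\subseteq U_j^*$ by including each element with probability $1-p^{1/k}$, all choices being independent. The target consists of a copy of $\Sigma_0$ on each $U_j$, together with the implications
\[
P_i\rto w,\qquad P_i=P_{i1}\cup\dots\cup P_{iT},\quad i\in[M].
\]
It has at most $TB+M\leq m$ implications. The probability that $P_{ij}$ lies in a given set $C_x$ is $p$. For a given deep set it is at most $p^{2-1/D}\leq2p^2$, because $1/p\leq s\leq 2^D$.

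Let $X_{j,x}$ be the union of the copy of $C_x$ in $U_j$ and all $U_{j'}$ with $j'\neq j$. These sets take the role of the critical sets in Example \ref{trans}. We say that the pair $(i,j)$ \emph{covers} the word $x$ if $P_i\subseteq X_{j,x}$, a condition on $P_{ij}$ alone. Let $\gamma_{ij}$ be the fraction of words covered by $(i,j)$.

\begin{lem}\label{good}
With probability at least $0.8$, the target is \emph{good} in the following sense:
\begin{itemize}
\item[(1)] for every $j$ and every $k$-element set $A\subseteq U_j^*$, the number of $i$ with $P_{ij}\cap A=\emptyset$ is at least $1$ and at most $2L$;
\item[(2)] $\sum_{i,j}\gamma_{ij}^2\leq30MTp^2$.
\end{itemize}
\end{lem}
\begin{proof}
The number in (1) is binomial with mean $L$. By Chernoff's bound, (1) fails with probability at most $T2^B\cdot2e^{-L/3}$. This is less than $0.1$, since $T\leq s\leq2^B$.

Two independent random words coincide with probability at most $1/(4s)\leq p$, and for distinct words $C_x\cap C_y$ is deep. Hence $\gamma_{ij}^2$ has expectation at most $3p^2$. By Markov's inequality, (2) fails with probability at most $0.1$.
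\end{proof}

\begin{proof}[Proof of Theorem \ref{mainH}]
We describe a procedure for answering queries. It keeps a set of \emph{revealed} pairs $(i,j)$, initially empty, for which it has read $P_{ij}$ completely.

For $X\subseteq S$, put $J(X)=\{j:U_j\not\subseteq X\}$. Call $X$ \emph{doubtful} if it respects all copies of $\Sigma_0$, omits $w$, and is neither $S\setminus\{w\}$ nor one of the $X_{j,x}$. By Lemma \ref{block}, a doubtful set has either $|J(X)|\geq2$, or $J(X)=\{j\}$ with $X\cap U_j$ deep.

A \emph{round} on a doubtful set $X$ goes as follows. Call $i$ \emph{compatible} if $P_{ij}\subseteq X$ for all revealed pairs $(i,j)$. For each compatible $i$, test whether $P_i\subseteq X$. If the test succeeds, reveal all pairs $(i,j)$ with $j\in J(X)$. The target rejects $X$ iff some test succeeds. The procedure consults the target only through rounds.

\emph{Membership queries.} A doubtful set is decided by one round. Any other set is declared accepted iff it contains $w$ and respects all copies of $\Sigma_0$. For a good target this is correct, since by Lemma \ref{good}(1) every $X_{j,x}$ contains some $P_i$.

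\emph{Equivalence queries.} Given a hypothesis $H$, choose $j$ for which the revealed pairs $(i,j)$ together cover at most half of the words. More than $s$ words remain uncovered. If $H$ accepts $X_{j,x}$ for an uncovered word $x$, return this set, which a good target rejects. Otherwise, by Lemma \ref{meet}, $H$ rejects $X=X_{j,x}\cap X_{j,y}$ for two distinct uncovered words $x,y$. This set is doubtful, and we run a round on it. If the target accepts $X$, return $X$. If not, then some pair $(i,j)$ covering $x$ has been newly revealed, and we start again with the same $H$.

All choices are made by a fixed rule. The procedure \emph{halts} as soon as more than $R$ pairs are revealed, or the revealed pairs alone exceed the bound $2L$ of Lemma \ref{good}(1), or no suitable $j$ exists.

For a good target, only the first cause of halting can occur. Indeed, while at most $R$ pairs are revealed, the Cauchy--Schwarz inequality gives
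\[
\sum_{(i,j)\text{ revealed}}\gamma_{ij}\leq\sqrt{30RMTp^2}=T/2,
\]
so a suitable $j$ exists. Our teacher follows the procedure if the target is good and the procedure has not halted, and gives arbitrary correct answers otherwise.

Now fix the coins of the learner, and run the procedure on the random target, without conditioning on its being good.

\begin{claim}
Given any history on which the procedure has not halted, the expected number of pairs newly revealed in the next round is at most $6L^2/M$.
\end{claim}

The history fixes the revealed sets $P_{ij}$, and these determine the outcomes of all successful tests. The only further information is that certain tests failed. Each event $P_i\not\subseteq X$ is increasing in the independent choices that define the unrevealed sets, whereas the success of a new test is decreasing. By Theorem \ref{Harris}, a new test is no more likely to succeed than if the unrevealed sets were drawn afresh.

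If $J(X)=\{j\}$ and $X\cap U_j$ is deep, the expectation is therefore at most $2Mp^2$. Otherwise fix distinct $j_1,j_2\in J(X)$. A compatible $i$ with $h$ unrevealed pairs $(i,j)$, $j\in J(X)$, contributes at most $hp^h$. This is always at most $p$, and it is at most $2p^2$ for $h\geq2$. If $h<2$, then $(i,j_1)$ or $(i,j_2)$ is revealed. There are at most $4L$ compatible $i$ of this kind, because $X$ omits at least $k$ elements from each of $U_{j_1}^*$ and $U_{j_2}^*$, and the procedure has not halted. The total is at most $4Lp+2Mp^2=6L^2/M$, as claimed.

Let $Q\leq MR/(100L^2)$. Each round either completes the answer to a query or reveals a new pair. So if more than $R$ pairs are revealed during the first $Q$ queries, this happens within $Q+R+1$ rounds. By the Claim and Markov's inequality, its probability is at most
\[
\frac{6L^2(Q+R+1)}{MR}\leq0.06+\frac{12L^2}M\leq0.1.
\]
Together with Lemma \ref{good}, this shows that with probability at least $0.7$ the target is good and the procedure answers all $Q$ queries. Then every hypothesis receives a counterexample. Averaging over the coins, we find a target on which the learner succeeds with probability at most $0.3$. Therefore
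\[
\QH(n,m,s)>\frac{MR}{100L^2}=\frac{M^2T}{12000L^4}=\Omega\Big(\frac{m^2\min(m,n)}{B^9}\Big),
\]
which gives the theorem for $c$ large enough.
\end{proof}

\begin{cor}
Let $n\leq m\leq n^{O(1)}$, and let $s$ be polynomial in $n$ and large enough for the hypotheses of Theorem \ref{AFP}. Then
\[
m^2n/(\log n)^{O(1)}\leq\QH(n,m,s)\leq O(m^2n).
\]
\end{cor}

\begin{rem}
Some bound on the size of hypotheses is necessary in Theorem \ref{mainH}. Run the argument of Lemma \ref{upper} on Horn targets with $\delta=1/4$. If no membership query qualifies, then the intersection of any two sets accepted by the majority $H$ is accepted by more than half of $\mathcal V$. So $H$ is a Horn function, and $O(mn)$ queries suffice with Horn hypotheses of unlimited size.
\end{rem}

Both of our screens need many clauses, and this limits the range of the parameters.

\begin{problem}\leavevmode
\begin{itemize}
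\item[(A)] How far can the condition $m\geq n^9$ in Theorem \ref{mainCNF} be relaxed?
\item[(B)] What is the order of $\QH(n,m,s)$ for polynomial $s$, when $n$ is much larger than $m$?
\end{itemize}
\end{problem}

\end{document}
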